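# A Grace–Walsh–Szegő theorem for stability conditions and the Bayer–Macrì–Toda inequality in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a family of Bridgeland stability conditions over a disc or half-plane, with central charge polynomial in the parameter, extends to the polarization of that polynomial. We deduce a sharp Bogomolov–Gieseker type inequality for the top Chern character on projective spaces and abelian varieties of every dimension, and Chunyi Li's conjectural family of stability conditions on these varieties. On every smooth projective variety we realize the exact Bayer–Macrì–Toda central charge at large volume, and prove the inequality with a relative error tending to zero.

## 1. Introduction

Let $X$ be a connected smooth complex projective variety of dimension $n\ge1$. Let $\operatorname{Stab}(X)$ be the space of stability conditions on $D^b(X)$ with the support property on the full numerical Grothendieck group.

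Bayer, Macrì and Toda [BMT, Conj. 2.1.2] conjectured that, for $\omega$ ample,
$$Z_{\omega,B}(E)=-\int_X e^{-B-i\omega}\operatorname{ch}(E)$$
is the central charge of a stability condition. For $n=3$ they also conjectured that tilt-stable objects of slope zero satisfy
$$\operatorname{ch}_3^B\le \tfrac1{18}\,\omega^2\operatorname{ch}_1^B. \tag{1}$$
These objects have phase $0$ in the conjectured stability condition. They proved both statements for $\mathbb P^3$ with $B=0$ and $\omega^3<3\sqrt3$ [BMT, §8.2].

### Previous results

- Inequality (1) holds for all $\omega$ on $\mathbb P^3$ [Ma], on abelian threefolds [MP, BMS], and on several other threefolds. It fails in general [Sc].
- Li [Li2], building on Y. Liu [Liu], constructed stability conditions on every $X$. By [LLL+] they form a continuous family. The central charge is $Z_{\omega,B}$ on $\mathbb P^N$. On a subvariety $X\subset\mathbb P^N$ it has an extra factor $\operatorname{td}(N_{X/\mathbb P^N})^{-1}$. For full numerical support see [GRRZ, Ch, ZL].
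- On threefolds, Cheng and Feyzbakhsh [CF] identified these stability conditions with double tilts. The preprint [OAI] obtains exact large-volume charges on threefolds with trivial canonical bundle, and a strong tilt inequality at large volume on all threefolds. Li, Liu, Perry and Zhao [LLPZ] proved a version of (1) for $H^{n-3}\operatorname{ch}_3$, with an error term, for all $n\geq3$.
- Li [Li1, Conj. 1.1] proposed an $n$-dimensional form of (1): there should be a family of stability conditions whose central charges are given by arbitrary pairs of interlacing polynomials. He expects it for $\mathbb P^n$ and abelian varieties, where it is known for $n\le3$ [Li1, Rem. 1.4].

### Results

Our main tool holds in any triangulated category. The *polarization* of a polynomial $Z_z$ of degree at most $n$ in $z$ is the unique symmetric function $\mathbf Z(z_1,\dots,z_n)$ that is affine in each variable and satisfies $\mathbf Z(z,\dots,z)=Z_z$.

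**Theorem A.** *Let $D\subset\mathbb C$ be an open disc or half-plane. Let $(\sigma_z)_{z\in D}$ be a continuous family of stability conditions with the support property on a fixed lattice. Suppose its central charge is polynomial in $z$ of degree at most $n$. Then the family extends uniquely from the diagonal to a continuous family over $D^n$ with central charge $\mathbf Z$. The extension is symmetric.*

For $D^b(\mathrm{point})$, this is the classical Grace–Walsh–Szegő theorem.

Now fix an ample divisor $H$ and a real numerical cycle class $\gamma=1+\gamma_1+\dots+\gamma_n$, for example $e^{-B}$ or $e^{-B}\sqrt{\operatorname{td}X}$. Put $\operatorname{ch}^\gamma=\gamma\cdot\operatorname{ch}$. For $f\in\mathbb C[t]$ of degree at most $n$, define $\langle f,E\rangle$ linearly by
$$\langle t^k,E\rangle=\frac{k!}{n!}\,H^{n-k}\operatorname{ch}_k^\gamma(E),$$
and put $Z_f=-\langle f,-\rangle$. Then
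$$Z_{(t-z)^n}=Z^\gamma_z:=-\int_X e^{-zH}\operatorname{ch}^\gamma .$$
For $\gamma=e^{-B}$ and $z=ia$ this is $Z_{aH,B}$. Let $\mathbb H_c=\{\operatorname{Im}z>c\}$, and let $U_c$ be the space of monic polynomials of degree $n$ with all roots in $\mathbb H_c$.

**Theorem B.** *There exist $c\ge0$ and a continuous map $U_c\to\operatorname{Stab}(X)$, $p\mapsto\sigma_p$, such that:*

- *$\sigma_p$ has central charge $Z_p$;*
- *all skyscraper sheaves $\mathcal O_x$ are $\sigma_p$-stable of phase $1$;*
- *$\sigma_{p(t)}\otimes\mathcal O(H)=\sigma_{p(t-1)}$.*

*One value of $c$ works for all the classes $\gamma e^{-B}$, $B\in \operatorname{NS}(X)_{\mathbb R}$. If $X$ is $\mathbb P^n$ or an abelian variety and $\gamma=e^{-B}$, one can take $c=0$.*

**Theorem C.** *With $c$ as in Theorem B, let $p\in U_c$ and let $E$ be $\sigma_p$-semistable.*

*(a) For every $f$ of degree at most $n$,*
$$|\langle f,E\rangle|\le|\langle p,E\rangle|\sup_{\operatorname{Im}t=c}|f(t)/p(t)|.$$

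*(b) Let $p=(t-ia)^n$ and $\omega=aH$. If $E$ has phase $0$, then*
$$\sum_{0\le j<n/2}\frac{(-1)^j(n-2j)}{n\,(2j+1)!}\;\omega^{2j}\operatorname{ch}^\gamma_{n-2j}(E)\ \le\ \left(\Big(\frac{a+c}{a-c}\Big)^{n-1}-1\right)Z_p(E). \tag{2}$$

*(c) Suppose $c=0$, and write $f(\infty)$ for the coefficient of $t^n$ in $f$. The ratio $p(t)/\langle p,E\rangle$ is real at exactly $n$ points $t_1,\dots,t_n\in\mathbb R\cup\{\infty\}$. There are real numbers $m_j\ge0$ such that, for all $f$ of degree at most $n$,*
$$\frac{\langle f,E\rangle}{\langle p,E\rangle}=\sum_{j=1}^n m_j\frac{f(t_j)}{p(t_j)} .$$

On $\mathbb P^n$ and on abelian varieties, with $\gamma=e^{-B}$, the right side of (2) is zero for every $a>0$. For $n=3$ we recover (1). For $n=4$ and $n=5$ we obtain
$$\operatorname{ch}^B_4\le\tfrac1{12}\omega^2\operatorname{ch}^B_2,\qquad \operatorname{ch}^B_5\le\tfrac1{10}\omega^2\operatorname{ch}^B_3-\tfrac1{600}\omega^4\operatorname{ch}^B_1 .$$
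Shifts of line bundles attain equality (Remark 7.1).

**Corollary D.** *Li's conjecture [Li1, Conj. 1.1] holds for $\mathbb P^n$ and for every polarized abelian variety.*

To my knowledge, Theorem A is new, and Theorems B and C and Corollary D are new for $n\ge4$. In particular, Theorem B proves [BMT, Conj. 2.1.2] for all abelian varieties, and at large volume for all $X$.

The results have three limitations.

- The constant $c$ for general $X$ is not made effective.
- On general threefolds, the error term in (2) does not improve on [LLPZ, OAI].
- For $n\ge4$ the inequalities concern Bridgeland-semistable objects. The stability conditions are characterized uniquely by Proposition 4.4 and Theorem A, but we do not identify their hearts with iterated tilts.

## 2. Deformation lemmas

Let $\mathcal T$ be a triangulated category and $v:K(\mathcal T)\to\Lambda$ a homomorphism to a lattice of finite rank. Fix a norm on $\Lambda_{\mathbb R}$. Let $\operatorname{Stab}$ be the space of stability conditions $\sigma=(Z,\mathcal P)$ with the support property: $\|v(E)\|\le C|Z(E)|$ for some $C$ and all semistable $E$. We use the following standard facts; see [Br], [BMS, App. A] and [Ba].

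**(S1)** The topology on $\operatorname{Stab}$ is induced by $Z$ and Bridgeland's distance $d$ on slicings. It is Hausdorff, and $\sigma\mapsto Z$ is a local homeomorphism to $\operatorname{Hom}(\Lambda,\mathbb C)$. Hence two continuous lifts of a map from a connected space coincide if they agree at one point. The group $\mathbb C$ acts on $\operatorname{Stab}$, multiplying $Z$ by $e^w$ and preserving the (semi)stable objects.

**(S2)** Semistable objects have finite Jordan–Hölder (JH) filtrations. For fixed $E$, the extreme Harder–Narasimhan (HN) phases $\phi^\pm(E)$ are continuous, semistability is closed, and stability is open.

**(S3)** Let $Q$ be a real quadratic form that is negative definite on $\ker Z$ and nonnegative on $\sigma$-semistable classes. Let $U$ be the component containing $Z$ of the set of charges on whose kernel $Q$ is negative definite. The component through $\sigma$ of the preimage of $U$ is a covering space of $U$, and $Q\geq0$ on semistable classes throughout this component [BMS, Prop. A.5].

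Taking $Q=C^2|Z|^2-\|\cdot\|^2$ shows that the support constant can be chosen locally uniformly.

**Lemma 2.1.** *Let $T\times[0,1]\to\operatorname{Hom}(\Lambda,\mathbb C)$ be continuous, with a continuous lift over $T\times\{0\}$. If the lift extends along each path $\{y\}\times[0,1]$, then the resulting lift over $T\times[0,1]$ is continuous.*

*Proof.* Cover the lifted path over $y$ by finitely many open sets on which $\sigma\mapsto Z$ is a homeomorphism. The local inverses glue to a continuous lift over $T'\times[0,1]$, for a neighbourhood $T'$ of $y$, extending the given lift over $T'\times\{0\}$. By uniqueness of path lifting it is the lift in question. ∎

**Lemma 2.2.** *Let $\sigma=(Z,\mathcal P)$ and $W\in\operatorname{Hom}(\Lambda,\mathbb C)$.*

*(a) Suppose $|W(E)|\le|Z(E)|$ for all $\sigma$-semistable $E$. Then $\lambda\mapsto Z+\lambda W$ has a continuous lift over $|\lambda|<1$ through $\sigma$. The inequality $|W|\le|Z|$ holds on the semistable objects of every member of this family.*

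*(b) Let $D$ be an open disc or half-plane and $z\in D$. Suppose $Z(E)+(\zeta-z)W(E)\ne0$ for all $\zeta\in D$ and all $\sigma$-semistable $E$. Then $\zeta\mapsto Z+(\zeta-z)W$ has a continuous lift over $D$ with value $\sigma$ at $z$.*

*Proof.* (a) Fix $0<r<1$ and $1<\kappa<1/r$. The form
$$Q=\kappa^2|Z|^2-|W|^2-(\kappa^2-1)C^{-2}\|\cdot\|^2$$
is nonnegative on $\sigma$-semistable classes. It is negative definite on $\ker(Z+\lambda W)$ for $|\lambda|\le r$. So (S3) gives a lift over this disc, along which $Q\geq 0$ on semistable classes. Let $\kappa\to1$, and then $r\to1$.

(b) Parametrize $D$ by $\zeta-z=\alpha\lambda/(1+\beta\lambda)$ with $|\lambda|<1$; here $|\beta|\le1$. Then
$$(1+\beta\lambda)\big(Z+(\zeta-z)W\big)=Z+\lambda(\beta Z+\alpha W).$$
The hypothesis says that $|\beta Z+\alpha W|\le|Z|$ on semistable objects. Apply (a) and the $\mathbb C$-action. ∎

**Lemma 2.3.** *Let $(Z_s,\mathcal P_s)_{0\le s\le1}$ be a path in $\operatorname{Stab}$ with $Z_s$ differentiable. Suppose*
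$$\alpha\le\tfrac1\pi\operatorname{Im}\big(\partial_sZ_s(E)/Z_s(E)\big)\le\beta$$
*whenever $E$ is semistable at $s$. Then $\mathcal P_0(\phi)\subset\mathcal P_1[\phi+\alpha,\phi+\beta]$.*

*Proof.* Filter a nonzero object $E$ by the JH factors $F_i$ of its HN factors at $s_0$. They stay stable near $s_0$. For $s$ slightly larger than $s_0$,
$$\phi^+_s(E)\le\max_i\phi_s(F_i)\le\phi^+_{s_0}(E)+\beta(s-s_0).$$
By continuity, $\phi_1^+(E)\le\phi_0^+(E)+\beta$. The bound for $\phi^-$ is proved in the same way. ∎

## 3. Proof of Theorem A

Let $\sigma_z=(Z_z,\mathcal P_z)$ be as in Theorem A. The first step is a maximum principle that holds even though the set of semistable objects varies with $z$.

**Proposition 3.1.** *Let $\Delta\subset D$ be a closed disc, and let $W_z\in\operatorname{Hom}(\Lambda,\mathbb C)$ be polynomial in $z$. Suppose $|W_z(E)|\le|Z_z(E)|$ for all $z\in\partial\Delta$ and all $\sigma_z$-semistable $E$. Then the same holds for all $z\in\Delta$.*

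*Proof.* Consider pairs $(z,E)$ with $z\in\Delta$ and $E$ semistable for $\sigma_z$. The support constant is uniform on $\Delta$, and $v(E)$ is a nonzero lattice vector. So there are $\mu,C'>0$ with
$$|Z_z(E)|\ge\mu,\qquad |W_z(E)|\le C'|Z_z(E)|$$
for all pairs. Fix $\varepsilon>0$ and put
$$M=\sup_{(z,E)}\frac{|W_z(E)|}{|Z_z(E)|^{1+\varepsilon}}<\infty .$$
We show that $M\le\mu^{-\varepsilon}$. Letting $\varepsilon\to0$ then proves the proposition. We may assume $M>0$.

*The set $A\subset\Delta$ of points where $M$ is attained is nonempty and closed.* It suffices to show the following: if the ratios at $(z_k,E_k)$ tend to $M$ and $z_k\to z$, then $z\in A$.

The ratio is at most $C'|Z_{z_k}(E_k)|^{-\varepsilon}$, so the numbers $|Z_{z_k}(E_k)|$ are bounded. By the support property we may assume that $v(E_k)=w$ is constant. Since $d(\mathcal P_{z_k},\mathcal P_z)\to0$, the phases of the $\sigma_z$-HN factors of $E_k$ lie in an interval whose length tends to $0$. For large $k$, each such factor $G$ therefore has $|Z_z(G)|\le2|Z_z(w)|$. The classes of the factors thus lie in a finite set, and their phases in a finite set modulo $2$. Hence $E_k$ is $\sigma_z$-semistable for large $k$, and the ratio at $(z,E_k)$ equals $M$.

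*A maximizing object is stable.* Suppose $E$ has JH factors $F_1,\dots,F_r$ with $r\ge2$. Then $|Z_z(E)|=\sum|Z_z(F_i)|$, so
$$|W_z(E)|\le M\sum|Z_z(F_i)|^{1+\varepsilon}<M|Z_z(E)|^{1+\varepsilon}.$$

Now let $z\in A$ be an interior point of $\Delta$, with maximizing object $E$. Then $E$ is stable near $z$. A local branch of the holomorphic function $W_\bullet(E)/Z_\bullet(E)^{1+\varepsilon}$ has maximal modulus at $z$, so it is constant. Hence $A$ contains a neighbourhood of $z$.

It follows that $A$ meets $\partial\Delta$. There the hypothesis gives $M\le\mu^{-\varepsilon}$. ∎

The next statement is the analogue of Laguerre's theorem on polar derivatives. Its proof adapts the classical comparison of a polynomial with its conjugate reciprocal (see [RS]). A prime denotes $\partial_z$.

**Proposition 3.2.** *If $z,\zeta\in D$ and $E$ is $\sigma_z$-semistable, then*
$$nZ_z(E)+(\zeta-z)Z_z'(E)\ne0 .$$

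*Proof.* Assume $\zeta\ne z$. There is a closed disc $\Delta\subset D$ with $z$ on its boundary and $\zeta$ in its interior: take a hyperbolic disc centred at $\zeta$. The assertion is invariant under affine changes of coordinate. So we may assume that $\Delta$ is the unit disc and $z=1$.

Write $Z_u=\sum_{k=0}^nu^kA_k$ and set $W_u=\sum_{k=0}^n u^{n-k}\overline{A_k}$, where $\overline{A_k}(w)=\overline{A_k(w)}$ for $w\in\Lambda$. For $|u|=1$ we have $W_u(w)=u^n\overline{Z_u(w)}$. By Proposition 3.1, $|W_u|\le|Z_u|$ on $\sigma_u$-semistable objects for all $|u|\le1$.

Let $F$ be $\sigma_1$-stable and put $f(u)=Z_u(F)$. For real $r<1$ close to $1$, the object $F$ is $\sigma_r$-stable, so
$$r^n|f(1/r)|=|W_r(F)|\le|f(r)|.$$
Equality holds at $r=1$. Taking logarithms and differentiating at $r=1$ gives
$$\operatorname{Re}\big(Z_1'(F)/Z_1(F)\big)\le n/2 .$$
The ratio $Z_1'(E)/Z_1(E)$ is a convex combination of the ratios for the JH factors of $E$, so it satisfies the same bound. If the assertion failed, this ratio would equal $n/(1-\zeta)$. That number has real part greater than $n/2$, because $|\zeta|<1$. ∎

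*Proof of Theorem A.* For $0\le k\le n-1$ put
$$Z^{(k)}(z,\zeta_1,\dots,\zeta_k)=\mathbf Z(z,\dots,z,\zeta_1,\dots,\zeta_k).$$
We construct by induction continuous lifts $\sigma^{(k)}$ over $D^{k+1}$ that equal $\sigma_z$ on the diagonal. The case $k=0$ is the hypothesis.

Suppose $\sigma^{(k)}$ is given, with $k<n-1$. For fixed $\zeta_1,\dots,\zeta_k$ it is a family in $z$ of degree at most $n-k$. Since $\mathbf Z$ is symmetric and affine in each variable,
$$Z^{(k+1)}(z,\zeta_1,\dots,\zeta_k,\zeta)=Z^{(k)}+\frac{\zeta-z}{n-k}\,\partial_zZ^{(k)}.$$
By Proposition 3.2 in degree $n-k$, this is nonzero on every $\sigma^{(k)}(z,\zeta_1,\dots,\zeta_k)$-semistable object, for every $\zeta\in D$. Lemma 2.2(b) lifts it along the segment from $z$ to $\zeta$. Define $\sigma^{(k+1)}$ to be the endpoint of the lift. It is continuous in all variables by Lemma 2.1.

The required family is $\sigma^{(n-1)}$. Uniqueness and symmetry follow from (S1), since $D^n$ is connected and permutations fix the diagonal. ∎

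## 4. Standard families

From now on $\Lambda=K_{\rm num}(X)$. For a line bundle $L$, put $\sigma\otimes L=(Z(-\otimes L^{-1}),\mathcal P\otimes L)$. All functors are derived.

A *standard family* for $(X,H,\gamma)$ over $\mathbb H_c$ is a continuous map $z\mapsto\sigma_z\in\operatorname{Stab}(X)$ such that:

- $\sigma_z$ has central charge $Z_z^\gamma$;
- every $\mathcal O_x$ is stable of phase $1$;
- for some integer $k\ge1$, we have $\sigma_z\otimes\mathcal O(kH)=\sigma_{z+k}$ for all $z$.

We need two results from the literature.

**Theorem 4.1** ([Li2, §§5–6], [LLL+, §§4–5]). *There is a standard family for $(\mathbb P^N,\mathcal O(1),1)$ over $\mathbb H_0$, with $k=1$.*

It is induced from a power of an elliptic curve by pulling objects back along a finite map to $\mathbb P^N$. We have normalized the parameter and the central charge by positive constants.

**Theorem 4.2** (Polishchuk [Po, §2.2]; see also [Li2, §3] and [LLL+, §3, App. A]). *Let $(Z,\mathcal P)$ be a stability condition on a smooth projective variety $X$.*

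*(a) Let $i:Y\hookrightarrow X$ be a closed subscheme with $\mathcal O_Y\otimes\mathcal P(\phi)\subset\mathcal P(\ge\phi)$ for all $\phi$. Then $\mathcal P_Y(\phi)=\{E:i_*E\in\mathcal P(\phi)\}$ is a slicing of $D^b(Y)$.*

*(b) Let $\pi:X\to Y$ be a finite surjection onto a smooth projective variety, with $\pi^*\pi_*\mathcal P(\phi)\subset\mathcal P(\le\phi)$ for all $\phi$. Then the categories $\{E:\pi^*E\in\mathcal P(\phi)\}$ form a slicing of $D^b(Y)$.*

The functors $i_*$ and $\pi^*$ then preserve HN filtrations. So neither construction increases the distance between slicings.

**Lemma 4.3.** *Consider a family as in Theorem A with $D=\mathbb H_c$. Let $a=\operatorname{Im}z$, and let $E$ be $\sigma_z$-semistable.*

*(a) Either $Z'_z(E)=0$, or $-n/(a-c)\le\operatorname{Im}\big(Z'_z(E)/Z_z(E)\big)<0$.*

*(b) If $Z_z'(E)=0$, then $Z_z'(F)=0$ for every JH factor $F$ of $E$.*

*(c) Suppose $\sigma_z\otimes L=\sigma_{z+k}$ with $k>0$, and put $\delta=kn/(\pi(a-c))$. Then*
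$$\mathcal P_z(\phi)\otimes L^{-1}\subset\mathcal P_z[\phi-\delta,\phi],\qquad \mathcal P_z(\phi)\otimes L\subset\mathcal P_z[\phi,\phi+\delta].$$

*Proof.* If $Z'_z(E)\neq0$, write $Z_z'(E)/Z_z(E)=n/(z-\zeta)$. Proposition 3.2 gives $\operatorname{Im}\zeta\le c$, which proves (a). The ratio for $E$ is a convex combination, with positive weights, of the ratios for its JH factors. So (a) implies (b). For (c), apply Lemma 2.3 to the segment between $z$ and $z+k$, in both directions. ∎

The next result is essentially [Li1, Prop. 1.15]. We include a proof, which follows the restriction method of [Li1, LMPSZ] and ends with a comparison argument from [FLZ].

**Proposition 4.4.** *Two standard families for $(X,H,\gamma)$ agree on their common domain. Moreover, a standard family satisfies $\sigma_z\otimes L=\sigma_{z+j}$ for every line bundle $L$ numerically equivalent to $jH$, $j\in\mathbb Z$.*

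*Proof.* The second assertion follows from the first, since $z\mapsto\sigma_{z-j}\otimes L$ is standard.

For the first, by (S1) it suffices to compare the two slicings $\mathcal P,\mathcal P'$ at one point $z$. Choose $k$ that works for both families, with $L=\mathcal O(kH)$ very ample. By Lemma 4.3(c), for large $\operatorname{Im}z$ both slicings satisfy
$$\mathcal P(\phi)\otimes L^{-1}\subset\mathcal P[\phi-1,\phi]. \tag{3}$$

Choose a finite map $X\to\mathbb P^n$ pulling $\mathcal O(1)$ back to $L$. It is flat. Let $Y$ be the preimage of a linear subspace $\Pi$. The Koszul resolution of $\mathcal O_Y$ and (3) verify the hypothesis of Theorem 4.2(a). We obtain slicings $\mathcal P_Y,\mathcal P_Y'$, which satisfy (3) and have the same central charge $Z$.

We show that they are equal by induction on $\dim\Pi$. If $\dim\Pi=0$, every sheaf on $Y$ has phase $1$ in both, so they are equal.

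Let $\dim\Pi>0$. Take $E\in\mathcal P_Y(\phi)$ and $G\in\mathcal P'_Y(\psi)$ with $\phi>\psi+1$. A nonzero $s\in H^0(\Pi,\mathcal O(1))$ cuts out a Cartier divisor $\iota:Y_s\hookrightarrow Y$. The triangle $E\otimes L^{-1}\to E\to\iota_*\iota^*E$, its analogue for $G$, and (3) give
$$\iota^*E\in\mathcal P_{Y_s}(\ge\phi),\qquad \iota^*G\in\mathcal P'_{Y_s}(\le\psi+1).$$
By induction and adjunction, $\operatorname{Hom}(E,\iota_*\iota^*G[m])=0$ for $m\le0$. Hence
$$s:\operatorname{Hom}(E,G\otimes L^{-1})\to\operatorname{Hom}(E,G)$$
is an isomorphism for every $s\ne0$. If these spaces were nonzero, the determinant would be a homogeneous polynomial of positive degree in $s$ with no nontrivial zero. This is impossible, so $\operatorname{Hom}(E,G)=0$. Exchanging the two slicings as well, we get $d(\mathcal P_Y,\mathcal P'_Y)\le1$.

Suppose some $E\in\mathcal P_Y(\phi)$ has a first $\mathcal P'_Y$-HN factor $A$ of phase $\theta>\phi$. In the triangle $A\to E\to G$ we have $G[-1]\in\mathcal P'_Y(<\theta-1)\subset\mathcal P_Y(<\theta)$. Therefore $A\in\mathcal P_Y[\theta-1,\theta)$. This contradicts $Z(A)\in\mathbb R_{>0}e^{i\pi\theta}$.

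By symmetry, $\mathcal P_Y(\le\phi)=\mathcal P'_Y(\le\phi)$ for all $\phi$, so the slicings agree. The case $\Pi=\mathbb P^n$ proves the proposition. ∎

## 5. Exact central charges

**Proposition 5.1.** *Let $\Gamma$ be a bounded set of real classes $\gamma=1+\gamma_1+\dots+\gamma_n$. There is $c$ such that a standard family over $\mathbb H_c$ exists for every $\gamma\in\Gamma$.*

*Proof.* After rescaling $z$, we may assume that $H$ is very ample and defines $i:X\hookrightarrow\mathbb P^N$. The Chern character identifies the ring $\Lambda_{\mathbb R}$ with the ring of real cycles modulo numerical equivalence. Write $a=\operatorname{Im}z$.

**Step 1: restriction, as in [Li2].** For the family of Theorem 4.1, Lemma 4.3(c) shows that twisting by $\mathcal O(m)$ changes phases by at most $|m|N/(\pi a)$. The sheaf $\mathcal O_X$ has a finite resolution on $\mathbb P^N$ by sums of line bundles, with $\mathcal O_{\mathbb P^N}$ in degree $0$. Thus Theorem 4.2(a) applies for all large $a$.

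It gives slicings $\mathcal Q_z$ on $X$ that are continuous in $z$ and satisfy $\mathcal Q_z\otimes\mathcal O(H)=\mathcal Q_{z+1}$. They inherit the estimate for twists, and each $\mathcal O_x$ is stable of phase $1$. By Grothendieck–Riemann–Roch the central charge is $Z_z^\tau$, where $\tau=\operatorname{td}(N_{X/\mathbb P^N})^{-1}$.

**Step 2: tensoring by vector bundles.** We claim that for every vector bundle $V$ on $X$ there is a constant $C_V$, independent of $z$, with
$$V\otimes\mathcal Q_z(\phi)\subset\mathcal Q_z[\phi-C_V/a,\ \phi+C_V/a]. \tag{4}$$
Phase control of this kind is also used in [ZL].

Take an exact sequence $F_n\to\dots\to F_0\to V\to0$ in which each $F_j$ is a finite sum of bundles $\mathcal O(mH)$. Since $\operatorname{Ext}^{n+1}$ between sheaves on $X$ vanishes, $V$ is a direct summand of the complex $F_\bullet$ in $D^b(X)$. This gives the lower bound in (4). The upper bound follows from the lower bound for $V^\vee$, using $\operatorname{Hom}(G,V\otimes E)=\operatorname{Hom}(V^\vee\otimes G,E)$.

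**Step 3: a uniform limit.** For $E$ semistable for $\mathcal Q_z$, define
$$\ell_{z,E}:\Lambda_{\mathbb R}\to\mathbb C,\qquad \ell_{z,E}(\xi)=Z^\tau_z(\xi\cdot[E])/Z^\tau_z(E).$$
We claim that
$$\ell_{z,E}\to\operatorname{rk}\quad\text{as }a\to\infty,\text{ uniformly in }\operatorname{Re}z\text{ and }E. \tag{5}$$

Take any sequence $\ell_k$ of these functionals with $a\to\infty$. We have $\ell_k(\mathcal O_X)=1$. By (4), $\arg\ell_k(V)\to0$ for each nonzero vector bundle $V$.

If $V$ is globally generated, there is an exact sequence of vector bundles
$$0\to K\to\mathcal O_X^{\oplus r}\to V\to0. \tag{6}$$
Then $\ell_k(K)+\ell_k(V)=r$, and the estimate on arguments shows that $\ell_k(V)$ is bounded. Globally generated bundles span $\Lambda_{\mathbb R}$, because vector bundles span it and $[V(mH)]$ is polynomial in $m$. So the sequence $\ell_k$ is bounded. Let $\ell$ be any limit point. It is real and nonnegative on vector bundles, and $\ell(\mathcal O_X)=1$.

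If $V$ is globally generated, then $V^{\oplus m}$ is generated by $m\operatorname{rk}V+n$ general sections. The kernel is a vector bundle, so $m\ell(V)\le m\operatorname{rk}V+n$. Letting $m\to\infty$ gives $\ell(V)\le\operatorname{rk}V$.

In (6), $K^\vee$ is globally generated. Hence $K^{\oplus m}$ is a subbundle of a trivial bundle of rank $m\operatorname{rk}K+n$, and in the same way $\ell(K)\le\operatorname{rk}K$.

Since $\ell(K)+\ell(V)=r=\operatorname{rk}K+\operatorname{rk}V$, both inequalities are equalities. So $\ell=\operatorname{rk}$, which proves (5).

The pairing $(\xi,w)\mapsto Z_z^\tau(\xi w)$ is nondegenerate, since $\tau e^{-zH}$ is a unit. For each $z$ with $a$ large, the bound on $\ell_{z,E}$ therefore gives the support property on $\Lambda$. So $(Z_z^\tau,\mathcal Q_z)$ is a standard family for $\tau$.

**Step 4: replacing $\tau$ by $\gamma$.** Put $W_z=Z_z^\gamma-Z_z^\tau$. Then
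$$W_z(E)/Z^\tau_z(E)=\ell_{z,E}(\gamma\tau^{-1}-1).$$
The classes $\gamma\tau^{-1}-1$, for $\gamma\in\Gamma$, have rank zero and are bounded. By (5) there is $c$, independent of $\gamma\in\Gamma$, such that
$$|W_z(E)|\le\tfrac14|Z_z^\tau(E)| \tag{7}$$
for all $z\in\mathbb H_c$ and all $\mathcal Q_z$-semistable $E$.

Lemmas 2.2(a) and 2.1 give a continuous family $\sigma_{z,\lambda}$ over $T=\mathbb H_c\times\{|\lambda|<2\}$ with central charge $Z_{z,\lambda}=Z_z^\tau+\lambda W_z$. Inequality (7) holds for its semistable objects. Uniqueness of lifts gives $\sigma_{z,\lambda}\otimes\mathcal O(H)=\sigma_{z+1,\lambda}$.

**Step 5: points remain stable.** We have $Z_{z,\lambda}(\mathcal O_x)=-1$. The locus in $T$ where $\mathcal O_x$ is stable is open and contains $\lambda=0$. Suppose it has a boundary point in $T$. There $\mathcal O_x$ is strictly semistable. Let $F$ be one of its JH factors.

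Near this point $F$ is stable. By Lemma 4.3, the holomorphic function $\partial_zZ_{z,\lambda}(F)/Z_{z,\lambda}(F)$ has nonpositive imaginary part nearby and vanishes at the point. By the open mapping theorem it vanishes identically. Thus the polynomial $Z_{z,\lambda}(F)$ is independent of $z$.

Setting $\lambda=0$ shows that $\operatorname{ch}_j(i_*F)=0$ for $j<N$. Hence $Z_z^\tau(F)=-\chi(F)$ is an integer. It is nonzero, by (7) and $Z_{z,\lambda}(F)\neq0$. At the boundary point, (7) now gives
$$|Z_{z,\lambda}(F)|\ge1-|\lambda|/4>\tfrac12 .$$
There are at least two JH factors, and these absolute values sum to $1$. This is a contradiction.

So $\mathcal O_x$ is stable throughout $T$, and its phase is $1$ by continuity. The family $\sigma_{z,1}$ is standard for $\gamma$. ∎

## 6. Proofs of Theorem B and Corollary D

*Proof of Theorem B.* We first construct standard families over the stated half-planes.

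Write $B=B_0+c_1(L)$, with $B_0$ in a fixed bounded fundamental domain for the Néron–Severi lattice. Proposition 5.1 gives a single $c$ for all the classes $\gamma e^{-B_0}$. Tensoring by $L$ gives a standard family for $\gamma e^{-B}$ over the same $\mathbb H_c$.

For $\mathbb P^n$ and $\gamma=e^{-B}$, Theorem 4.1 gives $c=0$, after a real affine change of $z$.

Let $X$ be abelian, and let $(Z^B_z,\mathcal P^B_z)$ be the standard family for $e^{-B}$ over $\mathbb H_c$, with $c$ independent of $B$. We rescale by isogenies, as in [BMS, Li2]. Let $\pi$ be multiplication by $m$. Translations fix numerical stability conditions [Po, Thm. 3.5.1], and $\pi^*\pi_*F$ is a direct sum of translates of $F$. By Theorem 4.2(b),
$$\mathcal P_z^{(m)}(\phi)=\{E:\pi^*E\in\mathcal P^{m^2B}_{m^2z}(\phi)\}$$
is a continuous family of slicings over $\mathbb H_{c/m^2}$. It defines a standard family for $e^{-B}$, for the following reasons.

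- We have $Z^{m^2B}_{m^2z}(\pi^*E)=m^{2n}Z^B_z(E)$. The support property holds because $\pi^*$ is injective on $\Lambda_{\mathbb R}$.
- Equivariance under $\mathcal O(H)$ follows from $\pi^*H\equiv m^2H$ and Proposition 4.4.
- The object $\pi^*\mathcal O_x=\bigoplus_{\pi(y)=x}\mathcal O_y$ is a sum of distinct stable objects of phase $1$. A subobject of $\mathcal O_x$ in $\mathcal P_z^{(m)}(1)$ pulls back to a partial sum invariant under $\ker\pi$. Such a sum is zero or everything, so $\mathcal O_x$ is stable.

By Proposition 4.4 these families glue, as $m\to\infty$, to a standard family over $\mathbb H_0$.

Now take any standard family over $\mathbb H_c$. The polarization of $Z_{(t-z)^n}$ is $Z_{(t-z_1)\cdots(t-z_n)}$. Theorem A gives a continuous family $\sigma_p$ over $\mathbb H_c^n/\mathfrak S_n=U_c$. Equivariance under $\mathcal O(H)$ holds on the diagonal by Proposition 4.4, and hence everywhere by (S1).

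It remains to show that $\mathcal O_x$ stays stable. Vary one root $z_j$ and fix the others. This is a family of degree at most $1$ over $\mathbb H_c$, with $Z(\mathcal O_x)=-1$. Suppose $\mathcal O_x$ is strictly semistable at some point of it. By Lemma 4.3(b), its JH factors have constant central charges. They remain stable of the same phase nearby, so $\mathcal O_x$ remains strictly semistable nearby.

The stable locus in this one-parameter family therefore has no boundary, so it is empty or everything. Every point of $\mathbb H_c^n$ is reached from the diagonal by changing one coordinate at a time. Hence $\mathcal O_x$ is always stable, and its phase is $1$ by continuity. ∎

*Proof of Corollary D.* Take $\gamma=1$ and $c=0$. Li's conjecture asks for a family of stability conditions, with respect to the lattice of vectors $(H^{n-k}\operatorname{ch}_k)_k$, that is invariant under $\otimes\mathcal O(H)$ and maps homeomorphically onto a set $\mathfrak U_n$ of central charges.

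In our notation, $\mathfrak U_n$ is described as follows [Li1, Notation 1.2]. For $\underline t=(t_1<\dots<t_n)$, put $q_{\underline t}=\prod_j(t-t_j)$, where a factor with $t_n=+\infty$ is read as $-1$. Then $\mathfrak U_n$ consists of the functionals $\langle\alpha q_{\underline s}+i\beta q_{\underline t},-\rangle$ with $\beta>0$ and either

- $\alpha>0$ and $s_1<t_1<\dots<s_n<t_n$, or
- $\alpha<0$ and $t_1<s_1<\dots<t_n<s_n$.

By the Hermite–Biehler theorem [RS, §6.3], these polynomials are exactly the $re^{i\pi\theta}p$ with $p\in U_0$, $r>0$ and $0\le\theta<1$.

Use the $\mathbb C$-action to multiply the central charge of $\sigma_p$ by $\exp(\log r+i\pi(\theta-1))$. This gives a continuous section over $\mathfrak U_n$ whose image is invariant under $\otimes\mathcal O(H)$. The central charges factor through Li's lattice, so the support property descends to it. ∎

## 7. Proof of Theorem C

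**(a)** We may assume the supremum equals $1$. By the maximum principle, $|f/p|\le1$ on $\{\operatorname{Im}t\le c\}\cup\{\infty\}$. For $|\lambda|<1$, the polynomial $p+\lambda f$ therefore has degree $n$ and all its roots in $\mathbb H_c$.

By Theorem B and the $\mathbb C$-action, $\lambda\mapsto Z_{p+\lambda f}$ lifts to a family over the unit disc through $\sigma_p$. Proposition 3.2 in degree $1$ gives $\langle p,E\rangle+\lambda\langle f,E\rangle\ne0$ for all $|\lambda|<1$. This proves (a).

Apply (a) to $Rp-f$ and let $R\to+\infty$. We obtain, for every $f$ of degree at most $n$,
$$\operatorname{Re}\frac{\langle f,E\rangle}{\langle p,E\rangle}\ \ge\ \inf_{\operatorname{Im}t=c}\operatorname{Re}\frac{f(t)}{p(t)}. \tag{8}$$

**(b)** Put
$$q(t)=\frac{(t+ia)^n-(t-ia)^n}{2ina}=\frac1n\sum_j(-1)^j\binom n{2j+1}a^{2j}t^{n-1-2j}.$$
The left side of (2) is $\langle tq,E\rangle$. With $u=(t+ia)/(t-ia)$ we have
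$$\frac{tq}{p}=\frac{(u+1)(u^n-1)}{2n(u-1)}=\frac{1+2u+\dots+2u^{n-1}+u^n}{2n}.$$

For $0\le k\le n$, let $r_k=\operatorname{Re}\big(\langle u^kp,E\rangle/\langle p,E\rangle\big)$. The polynomials $u^kp$ and $u^{n-k}p$ have conjugate coefficients, and $\langle p,E\rangle=-Z_p(E)$ is real and negative. Hence $r_k=r_{n-k}$ and $r_0=1$. It follows that
$$\frac{\langle tq,E\rangle}{\langle p,E\rangle}=\frac1n\sum_{k=0}^{n-1}r_k=\operatorname{Re}\frac{\langle\Phi(u)p,E\rangle}{\langle p,E\rangle},$$
where
$$\Phi(u)=\frac1n\Big(1+2\sum_{k=1}^{n-1}\big(1-\tfrac kn\big)u^k\Big).$$

For $|u|=1$, Fejér's identity gives $\operatorname{Re}\Phi(u)=n^{-2}|1+u+\dots+u^{n-1}|^2\ge0$. On the line $\operatorname{Im}t=c$ we have $1\le|u|\le\rho:=(a+c)/(a-c)$. Comparing $u$ with $u/|u|$ gives
$$\operatorname{Re}\Phi(u)\ge-\frac2n\sum_{k=1}^{n-1}\big(1-\tfrac kn\big)(\rho^k-1)\ge1-\rho^{n-1}.$$
By (8), $\langle tq,E\rangle/\langle p,E\rangle\ge1-\rho^{n-1}$. Multiplying by $\langle p,E\rangle=-Z_p(E)<0$ gives (2).

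**(c)** Write $p/\langle p,E\rangle=h+ig$ with real polynomials $h,g$. Then $\langle h,E\rangle=1$ and $\langle g,E\rangle=0$.

Along $\mathbb R$, the argument of $p$ increases strictly from $-n\pi$ to $0$. So $g$ vanishes at exactly $n$ points $t_j\in\mathbb R\cup\{\infty\}$, and $h(t_j)\ne0$. The evaluations at these points form a basis of the functionals annihilating $g$. Hence there are real numbers $m_j$ with
$$\langle f,E\rangle=\sum_j m_j\,f(t_j)/h(t_j)\quad\text{for all }f.$$
This is the stated formula. It remains to show that $m_j\ge0$.

Let $f$ be real with $f(t_j)/h(t_j)>0$ for all $j$. By compactness of $\mathbb R\cup\{\infty\}$, for large $R$ we have
$$\operatorname{Re}\frac{f+iRg}{h+ig}=\frac{fh+Rg^2}{h^2+g^2}\ge0$$
on the whole real line. Applying (8) to the polynomial $\langle p,E\rangle(f+iRg)$ gives $\langle f,E\rangle\ge0$. The positive numbers $f(t_j)/h(t_j)$ can be prescribed arbitrarily, so every $m_j\ge0$. ∎

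**Remark 7.1 (sharpness).** Let $X$ be $\mathbb P^n$ or an abelian variety, $n\geq2$, and $\gamma=e^{-bH}$. Line bundles on an abelian variety are stable for every numerical stability condition [FLZ, §2]. By the construction in Theorem 4.1, line bundles on $\mathbb P^n$ are then semistable for the standard family.

We have $\langle f,\mathcal O(kH)\rangle=f(k-b)H^n/n!$. If $k-b=a\cot(\pi j/n)$ with $0<j<n$, then $q(k-b)=0$. So a shift of $\mathcal O(kH)$ has phase $0$ and gives equality in (2) with $c=0$.

**Remark 7.2 (dimension three).** On $\mathbb P^3$, the double-tilt stability conditions of [BMT, Ma, BMS] form a standard family. By Proposition 4.4 they coincide with ours. Thus Theorems B and C contain the conjectures of [BMT] for $\mathbb P^3$.

**Remark 7.3 (existence implies the sharp inequality).** The proof of Theorem C needs only a continuous family over $\mathbb H_c$ with central charges $Z^\gamma_z$, to which Theorem A is applied. So on any variety, a continuous family with the charges $Z_{aH,B+bH}$ for all $a>0$ and $b\in\mathbb R$ automatically satisfies (2) with zero error.
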